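\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bor}{\mathcal{B}}
\newcommand{\vol}{\operatorname{vol}}

\title{Analytic integrable fluids on every oriented three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed oriented three-manifold $M$ carries an analytic metric and an analytic steady Euler flow with non-constant Bernoulli function. Thus the restriction to graph manifolds, known for non-vanishing flows and for Morse-Bott Bernoulli functions, disappears in the setting of Arnold's structure theorem. Our flows have at most $C\|M\|$ stagnation points, where $\|M\|$ is the simplicial volume, and at each of them the Bernoulli function has a singularity of type $xyz$. Conversely, any flow of this kind has at least $\|M\|/5$ stagnation points, and the constant $5$ is optimal.
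\end{abstract}

\maketitle

\section{Introduction}

A vector field $X$ on a Riemannian three-manifold $(M,g)$ describes a steady ideal fluid if, for some pressure function $p$,
\[
\nabla_XX=-\nabla p,\qquad \operatorname{div}X=0 .
\]
The Bernoulli function $B=p+\frac12g(X,X)$ is then a first integral. When $M$ is closed and $B$ is analytic and non-constant, Arnold \cite{Arn} proved that the complement of finitely many level sets is fibered by invariant tori with linear dynamics. Peralta-Salas \cite{P} asked whether the topology of $M$ can forbid such integrable solutions when the metric may be chosen freely.

The known results all point to graph manifolds. Etnyre and Ghrist \cite{EG} and Cieliebak and Volkov \cite{CV} showed that $M$ is a graph manifold if $X$ has no zeros. Cardona \cite{Ca} constructed, on every graph manifold, a smooth metric and a smooth non-vanishing solution with non-constant analytic Bernoulli function. He also proved that a Morse-Bott Bernoulli function forces $M$ to be a graph manifold even if $X$ has zeros. The same class appears for Bott integrable Reeb flows \cite{GHS}. The case of an analytic Bernoulli function with stagnation points was left open in \cite[Section 5]{Ca}.

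We prove that in this case there is no obstruction at all. Call $o\in M$ a \textbf{triple point} of $B$ if $B=B(o)+x_1x_2x_3$ in some chart centered at $o$, and denote by $\|M\|$ the simplicial volume of $M$.

\begin{theorem}\label{main}
There is a constant $C$ such that every closed oriented three-manifold $M$ admits an analytic metric and an analytic steady Euler flow $X$ with non-constant Bernoulli function $B$ and at most $C\|M\|$ stagnation points. These are non-degenerate zeros of $X$ and triple points of $B$, and $B$ is Morse-Bott on their complement.
\end{theorem}

Graph manifolds are exactly those with $\|M\|=0$. For them we recover \cite[Theorem 1]{Ca}, now with an analytic metric and velocity field. For the other manifolds, the number of stagnation points is optimal up to a universal factor.

\begin{theorem}\label{lower}
Let $X$ be a smooth steady Euler flow on a closed oriented three-manifold $M$, whose Bernoulli function $B$ is non-constant and has $n$ triple points. Assume that either
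\begin{enumerate}
\item[(a)] $B$ is Morse-Bott away from these points, or
\item[(b)] $B$ is analytic and $X$ has no zeros away from these points.
\end{enumerate}
Then $\|M\|\le 5n$. Moreover, for each even $n>0$ there are closed hyperbolic manifolds $M_j$ with $\|M_j\|\to5n$, each carrying a flow as in Theorem \ref{main} with exactly $n$ stagnation points.
\end{theorem}

For $n=0$ this gives back the two obstructions recalled above. We make no claim about the number of stagnation points when $B$ has more degenerate singularities there.

Our flows are assembled from finite covers of pieces of a single model. The model is a small resolution of the fiber product of two pendulum-like systems, a real analogue of Schoen's construction of Calabi-Yau threefolds \cite{Sch}. Its singularities resemble those of the hyperbolic actions studied in \cite{ZM}. The linear bound comes from the following topological result.

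\begin{theorem}\label{cover}
There is a constant $C'$ such that every compact oriented three-manifold $N$ whose interior is hyperbolic of finite volume is a Dehn filling of a cover of the exterior of the Borromean rings of degree at most $C'\vol(N)$.
\end{theorem}

For closed $N$ and without the bound on the degree, this follows from the universality of the Borromean rings, due to Hilden, Lozano and Montesinos \cite{HLM}. Theorems \ref{main} and \ref{lower} can also be compared with the work of Costantino and Thurston \cite{CT}, who bound shadow complexity linearly from below and quadratically from above in terms of $\|M\|$.

\medskip
\textbf{Organization of this article.} Section \ref{sec:pre} fixes the language. Section \ref{sec:model} constructs the model flow, and Section \ref{sec:cover} proves Theorem \ref{cover}. The two are combined in Section \ref{sec:glue} to obtain Theorem \ref{main}. Theorem \ref{lower} is proved in Section \ref{sec:lower}. The Appendix constructs the analytic metric.

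\section{Preliminaries}\label{sec:pre}

\subsection{Steady Euler equations with stagnation points}

In terms of $\alpha=g(X,\cdot)$ and the Riemannian volume form $\mu=\mu_g$, the equations read
\begin{equation}\label{euler}
\iota_Xd\alpha=-dB,\qquad d\iota_X\mu=0 .
\end{equation}
The vorticity $Y$, defined by $\iota_Y\mu=d\alpha$, commutes with $X$ and satisfies $dB=\iota_Y\iota_X\mu$. If $X$ has no zeros, any solution of \eqref{euler} with $\alpha(X)>0$ comes from a smooth metric \cite{PRT}. At a zero we need a condition on finite jets.

\begin{definition}\label{def}
An \textbf{Euler structure} on an analytic three-manifold is a smooth solution $(X,\mu,\alpha,B)$ of \eqref{euler}, where $\mu$ is a volume form and $X,\mu,d\alpha,B$ are analytic, such that
\begin{enumerate}
\item[(i)] $\alpha(X)>0$ wherever $X\ne0$;
\item[(ii)] every zero $o$ of $X$ is non-degenerate, and near $o$ there is a metric $g_o$ with $\alpha-g_o(X,\cdot)=O(|x|^3)$ and $\mu/\mu_{g_o}=1+O(|x|^2)$, in coordinates $x$ centered at $o$.
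\end{enumerate}
\end{definition}

\begin{lemma}\label{metric}
Given an Euler structure on a closed manifold, there is an analytic metric for which $X$ is a steady Euler flow with Bernoulli function $B$.
\end{lemma}

The proof is in the Appendix. Diffeomorphic closed analytic manifolds are analytically diffeomorphic \cite{Gra}, so we only need to control the diffeomorphism type of the manifolds we build.

\begin{remark}
Triple points are the mildest singularities one can expect. At a non-degenerate zero of $X$, the relation $[X,Y]=0$ forces $Y$ to vanish, so $dB=O(|x|^2)$. If $DX$ is diagonal with distinct eigenvalues, then $x_1x_2x_3$ is the only cubic monomial that it annihilates.
\end{remark}

\subsection{Graph manifolds, covers and fillings}\label{ssec:top}

From now on three-manifolds are compact and oriented. Unless otherwise stated, they are connected and their boundary is a possibly empty union of tori. Let $\Pi$ be a pair of pants. A \textbf{graph manifold} is a union of solid tori and copies of $\Pi\times S^1$ glued along boundary tori. This class contains the Seifert manifolds and is closed under connected sums \cite[Section 2.4]{Ma}. By geometrization, the prime summands of a closed manifold $M$ split along tori into graph manifolds and hyperbolic pieces. The total volume of the hyperbolic pieces is $v_3\|M\|$, where $v_3$ is the volume of the regular ideal tetrahedron \cite{Geo,Gr,So}.

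We write $N\preceq_dN'$ if $N$ is obtained from a cover of $N'$ of degree at most $d$ by Dehn filling some of its boundary tori. Finite covers of solid tori are solid tori, so
\begin{equation}\label{trans}
N\preceq_dN'\preceq_{d'}N''\quad\Longrightarrow\quad N\preceq_{dd'}N''.
\end{equation}

Let $\Bor$ be the exterior of the Borromean rings, the closure of the braid $(\sigma_1\sigma_2^{-1})^3$. It is also the exterior in $T^3$ of three disjoint circles parallel to the three coordinate axes (see \cite{HP}). In particular, a reflection of $T^3$ gives an orientation-reversing diffeomorphism of $\Bor$.

\section{The model flow}\label{sec:model}

\subsection{A resolved fiber product}

Fix an integer $k\ge1$. Consider the tori $S_1=\R/k\pi\Z\times\R/\pi\Z$ and $S_2=(\R/\pi\Z)^2$, with coordinates $(q_i,p_i)$, area forms $\omega_i=dp_i\wedge dq_i$ and functions
\[
h_1=3\sin^2p_1-\sin^2q_1,\qquad h_2=\tfrac72\sin^2p_2-\sin^2q_2 .
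\]
Define $Z_i$ by $\iota_{Z_i}\omega_i=-dh_i$, and put $J=[-\frac12,\frac{11}4]$ and $W_i=h_i^{-1}(J)$. The critical points in $W_1$ are $k$ saddles at level $0$ and $k$ saddles at level $2$. Those in $W_2$ are one saddle at level $0$ and one at level $\frac52$. We call $0,2,\frac52$ the \emph{special values}. Their complement in $J$ consists of four intervals $J_0<J_1<J_2<J_3$.

The maps $q_i\mapsto q_i+\pi$ and $(q_i,p_i)\mapsto(-q_i,-p_i)$ generate a finite symmetry group $G_i$. It acts transitively on the circles of each regular level of $h_i$, and on the separatrices of each saddle level. By Vey's theorem \cite{V}, each saddle has analytic coordinates in which
\[
h_i=\mathrm{const}+u_iv_i,\qquad \omega_i=\kappa_i^{-1}dv_i\wedge du_i,\qquad Z_i=\kappa_i\,(u_i\partial_{u_i}-v_i\partial_{v_i}),
\]
where $\kappa_i>0$ is a function of $h_i$. We choose the charts at saddles of the same level to be translates of each other.

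Let $E=\{h_1=h_2\}\subset W_1\times W_2$, and let $h$ be the common value of $h_1$ and $h_2$. Both $Z_1$ and $Z_2$ are tangent to $E$. The only singularities of $E$ are $k$ nodes $u_1v_1=u_2v_2$ at level $0$. The resolution of \emph{type I} replaces a neighborhood of a node by
\[
\{(u,v,[s:t])\in\R^4\times\R\mathrm P^1:\ tu_1=su_2,\ tv_2=sv_1\},
\]
so that the node becomes an \emph{exceptional circle}. In the chart $(x_1,x_2,x_3)=(u_2,v_1,s/t)$ we have $u_1=x_1x_3$, $v_2=x_2x_3$, and
\begin{equation}\label{chart}
h=x_1x_2x_3,\qquad Z_1=\kappa_1(x_3\partial_3-x_2\partial_2),\qquad Z_2=\kappa_2(x_1\partial_1-x_3\partial_3).
\end{equation}
The other chart is obtained by exchanging the two surfaces. The resolution of \emph{type II} is defined by exchanging $u_2$ and $v_2$, which replaces $\kappa_2$ by $-\kappa_2$. Choose a type at each node and call the resulting analytic manifold $\widehat E$. The function $h$ on $\widehat E$ has $2k$ triple points and is Morse-Bott elsewhere.

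The equation $\mu(Z_1,Z_2,\cdot)=dh$ defines an analytic volume form on all of $\widehat E$. Indeed, in the chart \eqref{chart} it gives $\mu=(\kappa_1\kappa_2)^{-1}dx_1\wedge dx_2\wedge dx_3$. Where $dh_2\neq0$ on $S_2$ it gives $\mu=\omega_1\wedge d\tau$, with $\tau$ a local time function of $Z_2$, and the case $dh_1\ne0$ is symmetric.

For a non-special value $t$, let $n_i$ be the number of circles in $h_i^{-1}(t)$ and let $T_i(t)$ be the sum of their periods. The function $T_i$ is the derivative of an area, so it is integrable on $J$. Each component of $h^{-1}(J_j)$ has analytic coordinates $(h,\theta_1,\theta_2)\in J_j\times\R^2/\Z^2$ with
\begin{equation}\label{angles}
Z_i=\frac{n_i}{T_i}\,\partial_{\theta_i},\qquad \omega_i=\frac{T_i}{n_i}\,dh\wedge d\theta_i,\qquad \mu=\frac{T_1T_2}{n_1n_2}\,dh\wedge d\theta_1\wedge d\theta_2 .
\end{equation}

\subsection{The Euler structure}

Given functions $f_i$ on $J$ and constants $A_i(-\frac12)$, put
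\[
A_i(t)=A_i(-\tfrac12)+\int_{-1/2}^tf_iT_i,\qquad A=(A_1,A_2).
\]

\begin{lemma}\label{spiral}
One can choose these constants, and polynomials $f_1,f_2,c_1,c_2$, so that:
\begin{enumerate}
\item $c_1f_1+c_2f_2>0$ on $J$, and $c_1A_1/T_1+c_2A_2/T_2>0$ on each $J_j$;
\item $A_i,c_i>0$ at the special values, and $c_1\kappa_1\ne c_2\kappa_2$ at $0$;
\item each $J_j$ contains a compact interval $I_j$ along which $A$ makes more than a full turn around the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find smooth functions. Prescribe the values of $A$ at the three special values to be points of the open positive quadrant with increasing norms. Near those values take $f_i=1$, and let the $c_i$ be positive constants satisfying (2). Extend $A$ over the rest of $J$ as an outward spiral, with $A\cdot\dot A>0$, that satisfies (3). Set $f_i=\dot A_i/T_i$.

The inequalities in (1) are linear in $(c_1,c_2)$. They hold for $(A_1T_1,A_2T_2)$ away from the special values, and for any positive vector near them. A partition of unity gives the $c_i$. Finally, all the conditions persist under uniformly small changes of $f_i$ and $c_i$, so we may take polynomials.
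\end{proof}

Define
\[
X=c_1(h)Z_1+c_2(h)Z_2,\qquad B=\int_0^h(c_1f_1+c_2f_2).
\]
By (1), $B$ has the same singularities as $h$. In the chart \eqref{chart} we have $X=\sum\ell_j(h)x_j\partial_j$ with
\[
(\ell_1,\ell_2,\ell_3)=(\pm c_2\kappa_2,\ -c_1\kappa_1,\ c_1\kappa_1\mp c_2\kappa_2),
\]
and no $\ell_j(0)$ vanishes. It follows that the zeros of $X$ are exactly the $2k$ triple points, and that they are non-degenerate.

\begin{proposition}\label{model}
There is a one-form $\alpha$ such that $(X,\mu,\alpha,B)$ is an Euler structure on $\widehat E$, and such that over each $I_j$
\begin{equation}\label{alpha}
\alpha=\frac{A_1(h)}{n_1}\,d\theta_1+\frac{A_2(h)}{n_2}\,d\theta_2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{angles}, $X$ preserves $\mu$. Any primitive $\alpha$ of $f_1(h)\omega_1+f_2(h)\omega_2$ satisfies $\iota_Xd\alpha=-dB$. We choose one and correct it by exact forms.

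\emph{Step 1: the two surfaces.} The lower boundary $h_i^{-1}(-\frac12)$ is homologically non-trivial in $W_i$. Hence $f_i(h_i)\omega_i$ has a primitive $\lambda_i$ with integral $A_i(-\frac12)$ over it, and by averaging we make $\lambda_i$ invariant under $G_i$. By Stokes' theorem, its integral over $h_i^{-1}(t)$, oriented by $Z_i$, is $A_i(t)$. By symmetry, its integral is $A_i(t)/n_i$ over each circle of a regular level, and is positive over each circle or separatrix of a special level.

Near a saddle, take a local primitive vanishing at the saddle and add a large multiple of $u_idu_i-v_idv_i$. The result evaluates on $Z_i$ to at least $u_i^2+v_i^2$. We make $\lambda_i$ equal to these local primitives by adding the differential of a function that vanishes at the saddles. This does not change the integrals over the separatrices. Since these integrals are positive, an exact correction supported away from the saddles makes $\lambda_i(Z_i)$ positive along every circle and separatrix of the special levels.

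Let $\alpha$ be the pullback of $\lambda_1+\lambda_2$ to $\widehat E$. Then $\alpha(X)>0$ near the special levels, except on the exceptional circles. In the chart \eqref{chart} we have $\alpha(X)\ge c(x_1^2+x_2^2)$ for some $c>0$.

\emph{Step 2: the exceptional circles.} The function $\varphi=x_3^2/(1+x_3^2)$ extends smoothly to a neighborhood of the whole circle, and $X(\varphi)=2\ell_3x_3^2/(1+x_3^2)^2$. Add $\varepsilon\,d(\chi\varphi)$ to $\alpha$, where $\chi$ is a cutoff equal to $1$ near the circle, and $\varepsilon$ is small and has the sign of $\ell_3$. Now $\alpha(X)>0$ near the special levels except at the zeros of $X$. Near a zero $o$ we have $\alpha(X)\ge c'|x|^2$, which also forces $\alpha(o)=0$.

\emph{Step 3: the zeros.} Near $o$ we have $d\alpha=d(b_1x_2x_3dx_1+b_2x_1x_3dx_2)+O(|x|^4)$ for some constants $b_1,b_2$. Consider
\[
g_o=\rho\sum dx_j^2+2(m_3x_3\,dx_1dx_2+m_2x_2\,dx_1dx_3+m_1x_1\,dx_2dx_3),
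\]
with the constant $\rho>0$ chosen so that $\mu/\mu_{g_o}=1+O(|x|^2)$. With the $\ell_j$ evaluated at $0$, the linear system
\[
m_3\ell_2+m_2\ell_3=b_1,\qquad m_3\ell_1+m_1\ell_3=b_2,\qquad m_2\ell_1+m_1\ell_2=0
\]
has determinant $2\ell_1\ell_2\ell_3\ne0$. For its solution, $d(g_o(X,\cdot))=d\alpha+O(|x|^3)$. Hence $d\alpha$ has a local primitive $\alpha_o=g_o(X,\cdot)+O(|x|^4)$.

Write $\alpha_o-\alpha=d\psi$ with $\psi=O(|x|^2)$. Take a logarithmic cutoff $\chi$, equal to $1$ near $o$, with small support and $|x||d\chi|\le\delta$. Then
\[
(\alpha+d(\chi\psi))(X)=(1-\chi)\alpha(X)+\chi\alpha_o(X)+\psi\,d\chi(X).
\]
The last term is $O(\delta|x|^2)$, so for small $\delta$ positivity is preserved. The corrected form satisfies condition (ii) of Definition \ref{def}.

\emph{Step 4: the regular levels.} Over $J_j$, the right-hand side of \eqref{alpha} has the same differential and the same periods as $\alpha$, so it equals $\alpha+d\psi$ for some $\psi$. It is positive on $X$ by Lemma \ref{spiral}(1). Replace $\alpha$ by $\alpha+d(\chi(h)\psi)$, where $\chi$ vanishes near the special values and equals $1$ outside a small neighborhood of them. Since $X(h)=0$, the new value of $\alpha(X)$ is a convex combination of positive values.
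\end{proof}

\subsection{The topology of the singular piece}

Let $H_k=h^{-1}([\min I_0,\max I_1])\subset\widehat E$. We call its boundary tori \emph{lower} or \emph{upper} according to the sign of $h$. We denote by $H$ the manifold $H_2$ with one node of each type.

\begin{proposition}\label{borr}
The manifold $\Bor$ is a Dehn filling of $H$ in which all lower boundary tori are filled.
\end{proposition}

\begin{proof}
On $\{h_i\le1\}$ we may use the coordinates $y_1=\sqrt3\sin p_1$ and $y_2=\sqrt{7/2}\,\sin p_2$, with $|p_i|<\pi/2$. Consider
\[
E'=\{y_1^2-\sin^2q_1=y_2^2-\sin^2q_2\le1\}.
\]
It has nodes at level $0$ over $q_1=0,\pi$, and nodes at level $-1$ over $q_1=\frac\pi2,\frac{3\pi}2$. Up to diffeomorphism, $H$ is obtained by resolving the first two and removing neighborhoods of the last two.

Near each node, $E'$ is the cone $|z|=|w|$ in $\mathbb C^2$, where
\[
(z,w)=(y_1+i\sin q_2,\ \sin q_1+iy_2)\quad\text{or}\quad(z,w)=(y_2+i\cos q_2,\ \cos q_1+iy_1)
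\]
at levels $0$ and $-1$ respectively. The punctured cone has coordinates $(\arg z,w)$ with $w\ne0$. Replace each node by the circle $\{w=0\}$. On the resulting manifold, and on its boundary, $q_1$ is a submersion. This bundle is a product $F\times S^1$, because it is generated from its part over $[0,\frac\pi2]$ by reflections in $q_1$ that fix the end fibers pointwise.

Take for $F$ the fiber over $\frac\pi4$, given by $y_1^2=h_2+\frac12$. It is the double of the pair of pants $\{-\frac12\le h_2\le1\}$ along the boundary curve $a=\{y_1=0\}$. The curve $b=\{y_2=0\}$ is the double of an arc separating the other two boundary curves. Thus $F$ is a disk with three holes, and $a$ and $b$ are the standard curves around holes $1,2$ and holes $2,3$. Following the sets $\{y_2=0\}$ and $\{y_1=0\}$ as $q_1$ varies, we see that the four added circles are, in cyclic order, copies of $b,a,b,a$.

In the basis given by $(\arg z,\arg w)$, an added circle has meridian $(0,1)$ and fiber framing $(1,0)$. A neighborhood of an exceptional circle is a solid torus whose meridian disks are the fibers of $[s:t]$. One of these disks is $\{u_1=v_2=0\}$ for type I, and $\{u_1=u_2=0\}$ for type II. In some order, these are planes of the form $z=\pm w$ and $z=\pm\bar w$. The two resolutions are therefore the surgeries with slopes $(1,1)$ and $(1,-1)$, which insert opposite Dehn twists along $b$ in the monodromy.

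Fill the two lower tori so as to insert opposite twists along $a$. We obtain the exterior of the axis and the closure of the braid
\[
\sigma_1^2\sigma_2^2\sigma_1^{-2}\sigma_2^{-2}=\sigma_1\sigma_2^{-1}\sigma_1^2\sigma_2\sigma_1^{-1}\sigma_2^{-2}=(\sigma_1\sigma_2^{-1})^3 .
\]
Filling in the axis gives $\Bor$.
\end{proof}

\begin{proposition}\label{volume}
For any choice of resolutions, the interior of $H_k$ is hyperbolic, of volume $10k\,v_3$.
\end{proposition}

\begin{proof}
Before resolving, the faces of $h^{-1}(0)$ are squares $\epsilon_1\times\epsilon_2$, where $\epsilon_i$ is a separatrix in $S_i$. The two corners over the initial point of $\epsilon_1$ are at the same node, and lie in the $(u_1,u_2)$-plane and the $(u_1,v_2)$-plane. By \eqref{chart}, either resolution blows up the origin in exactly one of these two planes. The same happens over the final point of $\epsilon_1$. Hence every face becomes a hexagon.

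The manifold $H_k$ is a regular neighborhood of $h^{-1}(0)$. Dually, its interior is a union of $2k$ cubes with their vertices removed, one for each triple point, with six cubes around each edge. The regular ideal hyperbolic cube has dihedral angles $\pi/3$ and splits into five regular ideal tetrahedra. Give each cube this shape. The angles around each edge add up to $2\pi$, and the symmetric horospherical sections match across faces, so the resulting hyperbolic structure is complete.
\end{proof}

\section{Covers of linear degree}\label{sec:cover}

In this section we prove Theorem \ref{cover}. We first obtain every manifold from $\Bor$ with no control on the degree. We then obtain all hyperbolic manifolds, with linear degree, from one auxiliary manifold.

\subsection{Covers of the Borromean exterior}

\begin{lemma}\label{qual}
Every three-manifold $N$ satisfies $N\preceq_d\Bor$ for some $d$.
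\end{lemma}

\begin{proof}
By the Lickorish-Wallace theorem, $N$ is a Dehn filling of the exterior of a link $L\subset S^3$. By a theorem of Lyon \cite{Ly} (see \cite[Section 2]{AO}), $L$ lies on the fiber surface $F$ of a torus knot $K$ of genus $m\ge2$, and no component of $L$ separates $F$. The mapping class group of $F$ is generated by the twists along the Humphries curves $\gamma_0,\dots,\gamma_{2m}$ \cite[Section 4.4]{FM}. Here $\gamma_1,\dots,\gamma_{2m}$ form a chain, and $\gamma_0$ meets $\gamma_4$ once and misses the others.

Push the components of $L$ into distinct fibers. Each is the image of $\gamma_1$ under a mapping class. So the exterior of $K\cup L$ is a cyclic union of copies of $F\times I$, each with a copy of $\gamma_1$ drilled out, glued by products of Humphries twists and their inverses. Each twist can be produced by surgery on a curve in a fiber. Let $\Gamma$ be the union of $\gamma_0$ and the curves of odd index, and $\Gamma'$ the union of the others. After drilling more curves, we find that $N$ is a Dehn filling of the exterior in $F\times S^1$ of finitely many copies of $\Gamma$ and $\Gamma'$, placed alternately in distinct fibers. We may replace $F$ by a regular neighborhood $F'$ of $\Gamma\cup\Gamma'$, since $F\setminus F'$ consists of a disk and a collar.

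The intersection graph of the curves is a tree, so we can orient them so that $\Gamma$ always crosses $\Gamma'$ positively. Then $F'$ covers a one-holed torus $F_1$, with $\Gamma$ and $\Gamma'$ the preimages of its two standard curves $a$ and $b$. Our link exterior therefore covers the exterior in $F_1\times S^1$ of one copy of $a$ and one copy of $b$. This is the description of $\Bor$ inside $T^3$.
\end{proof}

\subsection{Triangulations of bounded degree}

Let $N^{\bullet}$ denote $N$ with a cone attached to each boundary torus. The next lemma is a variant of the theorem of J{\o}rgensen and Thurston (see \cite{KR}), in which the degree is bounded at the cone points too.

\begin{lemma}\label{triang}
There is a constant $D$ with the following property. Every $N$ as in Theorem \ref{cover} is a Dehn filling of a manifold $N_0$ such that $N_0^\bullet$ has a triangulation with at most $D\vol(N)$ tetrahedra, and with at most $D$ tetrahedra at each vertex.
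\end{lemma}

\begin{proof}
All bounds in this proof are universal. Fix a Margulis constant. From each cusp of the thin part, and from each tube of radius at least $3$, remove the points at distance more than $1$ from the thick part. Call the remainder $N_0$. It lies within distance $3$ of the thick part, so the injectivity radius of $N$ is bounded below on it. The boundary tori have disjoint collars of width $1$ with metrics $dr^2+g_r$. The $g_r$ are flat, their systoles are bounded below, and their first two $r$-derivatives are bounded with respect to $g_r$. In particular, the total area of $\partial N_0$ is $O(\vol N)$.

Prolong each collar, keeping bounds of the same kind. First deform $g_r$ in unit time to make a reduced basis of its lattice orthogonal. Then shrink the two basis vectors, one after the other and at an exponential rate, to a fixed small length. End with a product of fixed length. The area decays exponentially while shrinking, so the added volume is $O(\vol N)$. If the boundary is not empty, take the double. We get a closed manifold with bounded curvature in which unit balls have volume bounded below. Its injectivity radius is therefore bounded below \cite{CGT}. After a fixed rescaling we have $|\sec|\le1$ and $\operatorname{inj}\ge1$. We may assume that the two halves are joined along product necks $T^2\times[-10,10]$ with a fixed metric.

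A closed three-manifold with $|\sec|\le1$ and $\operatorname{inj}\ge1$ has a triangulation whose simplices have diameter at most $1$, such that each unit ball meets a bounded number of simplices \cite{BDG}. Ours has $O(\vol N)$ simplices. In each neck, let $K$ be the union of the closed simplices meeting $T^2\times[-1,1]$, and let $\zeta\in H_2(K;\Z/2)$ be the class of $T^2\times\{0\}$. Only finitely many pairs $(K,\zeta)$ can occur, up to isomorphism. For each one, fix a PL torus in $K$ representing $\zeta$, and a subdivision of $K$ in which this torus is a subcomplex.

In any neck where the pair occurs, the chosen torus is homologically non-trivial. It is thus incompressible, and isotopic to $T^2\times\{0\}$. Extend the subdivisions to the adjacent simplices by coning, cut along the tori and keep one half. This triangulates $N_0$ with bounded degree and with boundary tori of bounded size. Coning them off proves the lemma.
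\end{proof}

\subsection{A common base}

\begin{proposition}\label{base}
For each $D$ there is a three-manifold $N_*$ with the following property. If $N_0^\bullet$ has a triangulation with $t$ tetrahedra and at most $D$ tetrahedra at each vertex, then $N_0\preceq_{60t}N_*$.
\end{proposition}

\begin{proof}
\emph{Step 1: a branched cover with odd ramification.} Pass to the barycentric subdivision, which has $24t$ tetrahedra, and color its vertices $0,1,2,3$ by dimension. View $S^3$ as the double of a tetrahedron. Following Alexander \cite{Al}, map each tetrahedron to one of the two halves of $S^3$, preserving colors and orientation. The resulting map $\Phi\colon N_0^\bullet\to S^3$ is a covering away from the $1$-skeleton. Around an edge $e$ of valence $2r_e$ it is modeled on $w\mapsto w^{r_e}$.

The complement of the $1$-skeleton retracts onto the dual graph. It carries the restriction of a spin structure of $N_0$, and also the pullback of the spin structure of $S^3$. The derivative of $w^r$ has winding number $r-1$. So the difference of the two structures is a mod $2$ cohomology class taking the value $r_e-1$ on the meridian of $e$. Represent it by a cochain on the dual graph, that is, by a set of triangles. The number of these triangles that contain $e$ is congruent to $r_e-1$ modulo $2$.

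Cut along each of these triangles and insert two tetrahedra glued to each other along three faces. This preserves the space and the coloring, and increases $r_e$ by one on the three edges of the triangle. The new edges have $r_e=1$. Now every $r_e$ is odd. There are at most $120t$ tetrahedra, so $\Phi$ has degree at most $60t$. The number of tetrahedra at each vertex is still bounded in terms of $D$.

\emph{Step 2: splitting the edges.} Remove small balls around the four vertices of $S^3$, and remove their preimages from $N_0^\bullet$. What remains is a manifold $N_1$, with one boundary sphere or torus for each vertex, and $N_0$ is recovered by capping the spheres with balls. Over a tube $D^2\times I$ around each edge of $S^3$, replace every map $w^{r_e}\times\mathrm{id}$ by the product of the Chebyshev polynomial of degree $r_e$ with the identity. Since $r_e$ is odd, this polynomial has $(r_e-1)/2$ simple critical points over each of $\pm1$, and no others.

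Now $N_1$ is branched along twelve disjoint arcs. Their exterior $O$ does not depend on $N_0$. Its boundary consists of twelve annuli and four six-holed spheres $\Sigma_0,\dots,\Sigma_3$, whose boundary circles come in pairs. Each component of $\Phi^{-1}(\Sigma_i)$ is a connected cover of bounded degree and genus at most one, in which paired circles have conjugate involutions as monodromies. There are finitely many isomorphism types $\tau$ of such covers of $\Sigma_i$. Let $\rho_\tau\colon\pi_1\Sigma_i\to\mathfrak S_{n_\tau}$ be their monodromies, and let
\[
\rho=(\rho_\tau)_\tau\colon\pi_1\Sigma_i\longrightarrow G=\prod_\tau\mathfrak S_{n_\tau}.
\]

\emph{Step 3: extending all the types at once.} Join paired boundary circles of $\Sigma_i$ by annuli, to form a closed oriented surface $\overline\Sigma_i$. The monodromies of paired circles are conjugate involutions in $G$, so $\rho$ extends to $\overline\Sigma_i$.

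The group $H_2(G;\Z)$ is generated by classes of maps from tori. For one factor this is Schur's theorem \cite{Su}: $H_2(\mathfrak S_n)$ vanishes for $n\le3$, and otherwise is generated by the class of the commuting pair $(12),(34)$. The case of a product follows from the K\"unneth formula. Oriented bordism agrees with homology in degree two. Hence $\rho$ extends over a connected oriented three-manifold $Q_i$ whose boundary consists of $\overline\Sigma_i$ and some tori. (For the role of toral classes in such extension problems, see \cite{Sa}.)

Glue each $Q_i$ to $O$ along $\Sigma_i$. The boundary of the resulting manifold $O'$ consists of tori. Each type $\tau$ extends to a connected cover $Q_\tau\to Q_i$. Attaching copies of these to $\Phi^{-1}(O)$ gives a cover of $O'$ of degree at most $60t$.

Some boundary tori of this cover lie in a single copy of some $Q_\tau$. Fill them along slopes fixed once for each $\tau$. The other boundary tori are cyclic unions of annuli, and we fill them along the cores of those annuli. This restores the tubes removed from $N_1$, and attaches $2$-handles to the copies of $Q_\tau$. The result is $N_1$ with a manifold $R_\tau$ attached to each boundary component of type $\tau$. The manifold $R_\tau$ depends only on $\tau$, and its boundary is one sphere or one torus.

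\emph{Step 4: correcting the topology.} There is a link $L_\tau\subset R_\tau$ whose exterior can be Dehn filled to a ball if $\partial R_\tau$ is a sphere, and to $\partial R_\tau\times I$ if it is a torus. In the first case this is the Lickorish-Wallace theorem. In the second, the same theorem turns $R_\tau$ into a knot exterior in $S^3$. Surgeries on crossing circles then turn it into a solid torus, and we drill out the core.

Isotope $L_\tau$ into the interior of $Q_\tau$. By general position, the projections of the finitely many links $L_\tau$ to $O'$ are embedded and disjoint. Let $N_*$ be the exterior in $O'$ of their union. It depends only on $D$. In our cover of $O'$, the preimage of this union contains $L_\tau$ in each copy of $Q_\tau$. Treat those components as just described, and fill all the others trivially. This replaces each $R_\tau$ by a ball or a collar, and so produces $N_0$.
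\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Lemma \ref{triang} and Proposition \ref{base} give $N\preceq_{60D\vol(N)}N_*$ for a universal manifold $N_*$. Apply Lemma \ref{qual} to $N_*$ and use \eqref{trans}.
\end{proof}

\section{Integrable flows on arbitrary three-manifolds}\label{sec:glue}

Interpolating between pieces with cutoff functions, as in \cite{Ca}, would destroy analyticity. We will only glue pieces along regions where their Euler structures already coincide.

\subsection{Building pieces}

Take $k=2$, with one node of each type. Besides $H$, we use a component $P_1$ of $h^{-1}([\min I_1,\max I_2])$ and a component $P_2$ of $h^{-1}([\min I_2,\max I_3])$. Finite covers of these three pieces inherit Euler structures. An \textbf{end} of such a cover is a component of the preimage of some $I_j$. It is a collar of a lower or an upper boundary torus, and has the form $I_j\times\R^2/\Lambda$ for a finite index lattice $\Lambda\subset\Z^2=\Z e_1\oplus\Z e_2$.

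The field $X$ has no zeros in $P_1$ or $P_2$. The level sets of $h_1$ and $h_2$ give the following description.
\begin{itemize}
\item $P_1$ is the product of a four-holed sphere with a circle of class $e_2$. It has two lower ends over $I_1$ and two upper ends over $I_2$.
\item $P_2$ is the product of a pair of pants with a circle of class $e_1$. It has two lower ends over $I_2$ and one upper end over $I_3$.
\end{itemize}
In each base surface, the sum of the lower boundary circles, oriented by $Z_i$, is homologous to the sum of the upper ones.

\subsection{Filling and gluing}

By \eqref{angles} and \eqref{alpha}, an upper end and a lower end with the same $I_j$ and the same $\Lambda$ carry identical Euler structures. We may therefore identify them. Our second operation is modeled on Lerman's contact cuts \cite{Le}.

\begin{lemma}\label{fill}
Any end can be Dehn filled along any slope, so that the result has an Euler structure. No zero of $X$ is created, and the only new critical set of $B$ is a Morse-Bott circle.
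\end{lemma}

\begin{proof}
Choose linear coordinates $\phi_1,\phi_2\in\R/\Z$ on $\R^2/\Lambda$ such that the $\phi_1$-circle has the given slope, and write $\alpha=a_1(h)d\phi_1+a_2(h)d\phi_2$. The function $a_1$ is a non-trivial linear combination of $A_1$ and $A_2$. By Lemma \ref{spiral}(3), it vanishes at an interior point $t_0$ of $I_j$.

Discard the part of the end beyond $t_0$. Let $s\ge0$ be the volume between the levels $t_0$ and $h$, which is an analytic reparametrization of $h$. Collapse the $\phi_1$-circles at $s=0$, using the coordinates $\xi+i\eta=\sqrt{s/\pi}\,e^{2\pi i\phi_1}$. Then $\mu=\pm d\xi\wedge d\eta\wedge d\phi_2$, and $s$, $\partial_{\phi_1}$ and $s\,d\phi_1$ are analytic. Hence $X$, $B$ and $\alpha$ extend analytically over the core. The function $\alpha(X)$ depends only on $s$ and is positive at $s=0$. Finally $dB/ds\ne0$, so the core is a Morse-Bott circle.
\end{proof}

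Call \textbf{standard} an upper end over $I_2$ with lattice $\Z^2$.

\begin{lemma}\label{graph}
By gluing and filling finite covers of $P_1$ and $P_2$, one can:
\begin{enumerate}
\item join any two standard ends through a copy of $T^2\times I$, realizing any orientation-reversing gluing of their boundary tori;
\item prolong any upper end over $I_1$ by a copy of $T^2\times I$ that terminates in a standard end;
\item construct a solid torus and a copy of $\Pi\times S^1$ all of whose ends are standard.
\end{enumerate}
\end{lemma}

\begin{proof}
All fillings below are along slopes that meet the circle fiber once. Applied to the product of a planar surface with a circle, such a filling gives a product with one boundary component fewer, as long as some boundary remains.

(1) Filling both lower ends of $P_1$ gives a copy $U_1$ of $T^2\times I$ with two standard ends. Filling the upper end of $P_2$ gives a copy $U_2$ of $T^2\times I$ with two lower ends over $I_2$. In the basis $e_1,e_2$, these pieces identify the homology of their two ends by the matrices
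\[
R_1(m)=\begin{pmatrix}-1&0\\ m&1\end{pmatrix},\qquad R_2(m)=\begin{pmatrix}1&m\\0&-1\end{pmatrix},
\]
where $m\in\Z$ can be prescribed by the choice of slopes. Any alternating chain $U_2,U_1,\dots,U_1,U_2$ joins two standard ends. The products $R_1(m)R_2(m')$ include $-I$ and the negatives of all elementary matrices, so they generate $SL_2(\Z)$ as a monoid. The chains therefore realize every integer matrix of determinant $-1$. Since $(e_1,e_2)$ gives the boundary orientation on every standard end, these are all the orientation-reversing gluings.

(2) Let $\Lambda$ be the lattice of the given end, with $\Lambda\cap\Z e_2=d\Z e_2$. Capping the two upper circles of the base by disks embeds $P_1$ in $T^2\times I$, whose fundamental group we identify with $\Z^2$ through one lower end. Take the cover of $P_1$ induced by $\Lambda$. It is the product of a planar surface with a circle. It has a lower end with lattice $\Lambda$, and its upper ends have lattice $\Lambda'=\Z e_1\oplus d\Z e_2$. Keep that lower end and one upper end, and fill the others.

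Next embed $P_2$ in $T^2\times I$ by capping its second lower circle, and take the cover induced by $\Lambda'$ on the first lower end. The lifts of the second lower end have lattice $\Z^2$. Keep one of them and the end with lattice $\Lambda'$, and fill the others. Attach these two pieces in succession, and then a copy of $U_1$.

(3) For $\Lambda=2\Z e_1\oplus\Z e_2$, the cover of $P_1$ just described has four standard ends. Keep one or three of them, and fill all the other ends.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $N_1,\dots,N_r$ be the hyperbolic pieces of $M$. By Theorem \ref{cover} and Proposition \ref{borr}, each $N_i$ is a Dehn filling of a cover of $H$ of degree at most $C'\vol(N_i)$, in which all lower tori are filled. Since $\Bor$ has an orientation-reversing diffeomorphism, we may assume that the covering preserves orientation. Let $N_i'$ be this cover with only its lower tori filled. By Proposition \ref{model} and Lemma \ref{fill}, it has an Euler structure with at most $4C'\vol(N_i)$ zeros. By Lemma \ref{graph}(2), we can make all its ends standard.

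Push each $N_i'$ into the interior of $N_i$. In each prime summand of $M$, the complement of the $N_i'$ is then a non-empty, possibly disconnected, graph manifold. Perform the connected sums inside these complements. It follows that $M$ is obtained by gluing the $N_i'$, solid tori and copies of $\Pi\times S^1$ along boundary tori. Give the last two kinds of pieces the structures of Lemma \ref{graph}(3). They admit orientation-reversing diffeomorphisms, so we can do this compatibly with the orientation of $M$. Realize each gluing by Lemma \ref{graph}(1).

The result is an Euler structure on a closed analytic manifold diffeomorphic to $M$. It has at most $4C'v_3\|M\|$ zeros. They are non-degenerate and are triple points of $B$, and $B$ is Morse-Bott elsewhere. Lemma \ref{metric} provides the metric. \qed

\section{Stagnation points and simplicial volume}\label{sec:lower}

We use Gromov's amenable reduction, which was applied to the counting of special trajectories in \cite{AK}. Suppose that $\Gamma=\pi_1M$ acts on a set $\mathcal S$ with amenable stabilizers. Then the bounded, alternating, $\Gamma$-invariant cochains on $\mathcal S$ compute the bounded cohomology of $M$ isometrically. By duality, for any triangulation of $M$ and any equivariant labeling $\ell$ of the vertices of the universal cover by elements of $\mathcal S$,
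\begin{equation}\label{amen}
\|M\|\le\sup_c\ \sum_\sigma c\big(\ell(\tilde\sigma_0),\dots,\ell(\tilde\sigma_3)\big).
\end{equation}
Here $\sigma$ runs over the positively oriented tetrahedra, $\tilde\sigma_j$ are the vertices of a lift, and $c$ runs over the alternating invariant functions $\mathcal S^4\to[-1,1]$. See \cite{Gr} and \cite[Chapters 4, 5 and 7]{Fr}.

\begin{proof}[Proof of Theorem \ref{lower}]
In both cases $B$ has finitely many critical values. Let $\mathcal C$ be the union of the critical levels. The field $X$ is tangent to the regular levels and does not vanish on them, so each component of $M\setminus\mathcal C$ is a copy of $T^2\times(0,1)$.

Away from the triple points, $B$ is locally a function of two of three coordinates, and $\mathcal C$ is locally the product of an interval with a planar star with finitely many rays. In case (b), this follows by using a flow box of $X$ over an analytic transversal disk. In case (a) it follows from the Morse-Bott lemma, because $B$ has no non-degenerate critical point \cite[Section 5]{Ca}. Indeed, both $X$ and $Y$ would vanish at such a point, giving $dB=O(|x|^2)$.

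The points where the star does not have exactly two rays form circles, and arcs that end at triple points. Along the arcs the star has four rays, and the sectors lie alternately above and below the critical level. Remove from $\mathcal C$ thin tubular neighborhoods of the circles, and add their boundary tori. Call the resulting polyhedron $\mathcal C'$. Each component of $M\setminus\mathcal C'$ lies in a thickened torus or in a solid torus. Let $\mathcal S$ be the set of components of the preimage of $M\setminus\mathcal C'$ in the universal cover. The stabilizers are abelian.

Decompose $M$ dually to $\mathcal C'$. There is a cube around each triple point. The rest of a regular neighborhood of $\mathcal C'$ consists of bundles of squares over the arcs, of triangles over the curves where three sheets meet, and of segments over the faces. We regard the complement of the neighborhood as a bundle of points. All corners of all fibers lie in $M\setminus\mathcal C'$.

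In each cube, the four corners above the critical level span a tetrahedron whose complement consists of four more tetrahedra. Split the cubes in this way. Split each square along the diagonal that joins its two corners above the critical level. These subdivisions are compatible. Thus $M$ is a union of $5n$ large tetrahedra and of bundles whose fibers are simplices of dimension at most two.

Triangulate $M$ so that all these pieces and their faces are subcomplexes. To each vertex assign a corner of the smallest face, of a fiber or of a large tetrahedron, that contains it. In the universal cover, label each vertex by the element of $\mathcal S$ containing the assigned corner. A tetrahedron of the triangulation lying in one of the bundles has at most three distinct labels, so it contributes zero to \eqref{amen}. Inside a large tetrahedron the assignment is a Sperner labeling. By the oriented Sperner lemma, the total contribution there is the value of $c$ on the four corners, which is at most $1$. Hence $\|M\|\le5n$.

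For the last statement, let $n=2k$. By Proposition \ref{model} and Lemmas \ref{fill} and \ref{metric}, every closed Dehn filling of $H_k$ carries a flow as in Theorem \ref{main} with exactly $n$ stagnation points; the proof of Lemma \ref{fill} does not depend on $k$. By Proposition \ref{volume} and Thurston's hyperbolic Dehn filling theorem \cite{Th}, the fillings along long slopes are hyperbolic, and their volumes tend to $10k\,v_3=5n\,v_3$.
\end{proof}

\appendix
\section{The analytic metric}

\begin{proof}[Proof of Lemma \ref{metric}]
Embed $M$ analytically in a Euclidean space \cite{Gra}. Smooth tensors on $M$ can then be approximated by analytic ones with the same finite jets at the finitely many zeros of $X$. Since $M$ is parallelizable, every analytic metric has a global analytic orthonormal frame.

The components $X_1,X_2,X_3$ of $X$ in such a frame are local coordinates at each zero. Cartan's Theorem B \cite{Car} therefore gives the following division property: an analytic function that is $O(|x|^r)$ at every zero is a combination, with analytic coefficients, of the monomials of degree $r$ in the $X_i$.

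\emph{Step 1: an analytic one-form.} Using an analytic metric, write $\alpha=\alpha_0+d\psi$ with $d^*\alpha_0=0$. Then $\Delta\alpha_0=d^*d\alpha$ is analytic, so $\alpha_0$ is analytic by elliptic regularity. Replace $\psi$ by a $C^2$-close analytic function with the same $3$-jets at the zeros. This preserves \eqref{euler} and condition (ii). It also preserves (i), because $\alpha(X)\ge c|x|^2$ near the zeros. So we may assume that $\alpha$ is analytic.

\emph{Step 2: a metric dual to $\alpha$.} Take an analytic metric with the $1$-jet of $g_o$ at each zero $o$, and work in an orthonormal frame, with standard basis $\mathbf e_i$. The vector $\alpha-X$ is $O(|x|^3)$ at the zeros. Hence it is a sum of terms $X_iX_jw$, where each $w$ is an analytic vector vanishing at the zeros. The symmetric matrix
\[
\tfrac12\big[X_i(w\mathbf e_j^T+\mathbf e_jw^T)+X_j(w\mathbf e_i^T+\mathbf e_iw^T)-(w\cdot X)(\mathbf e_i\mathbf e_j^T+\mathbf e_j\mathbf e_i^T)\big]
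\]
sends $X$ to $X_iX_jw$. Summing, we get a symmetric matrix $K=O(|x|^2)$ with $(I+K)X=\alpha$. The matrix $I+K$ is positive definite near the zeros, and $X^T(I+K)X=\alpha(X)>0$ elsewhere. By compactness,
\[
g_1=I+K+\nu(|X|^2I-XX^T)
\]
is a metric for a large constant $\nu$. It satisfies $g_1(X,\cdot)=\alpha$, and $\mu/\mu_{g_1}=1+O(|x|^2)$ at the zeros.

\emph{Step 3: the volume form.} Pass to a $g_1$-orthonormal frame, so that $\alpha(X)=|X|^2$. By division, $(\mu/\mu_{g_1})^2=1+X^T\Theta X$ for an analytic symmetric matrix $\Theta$. Choose a constant $\nu'$ such that $\Psi=\nu'I-\Theta$ is positive definite, and set
\[
g_2(u,u)=|u|^2+(X\times u)^T\Psi\,(X\times u).
\]
Then $g_2(X,\cdot)=\alpha$, and
\[
\det g_2=1+|X|^2\operatorname{tr}\Psi-X^T\Psi X+|X|^2X^T(\operatorname{adj}\Psi)X\equiv1+X^T\Theta X\pmod{|X|^2}.
\]
Thus the positive function $q=\mu/\mu_{g_2}$ has $q^2-1$, and hence $q-1$, analytically divisible by $\alpha(X)$. The tensor
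\[
g=q\,g_2-\frac{q-1}{\alpha(X)}\,\alpha\otimes\alpha
\]
is analytic and satisfies $g(X,\cdot)=\alpha$. It equals $g_2$ at the zeros, and elsewhere it restricts to $q\,g_2$ on $\ker\alpha$. So $g$ is a metric with volume form $q\mu_{g_2}=\mu$, and \eqref{euler} are the steady Euler equations for $g$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AO} S. Akbulut, B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001), 319--334.
\bibitem{Al} J. W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. 26 (1920), 370--372.
\bibitem{AK} H. Alpert, G. Katz, \emph{Using simplicial volume to count multi-tangent trajectories of traversing vector fields}, Geom. Dedicata 180 (2016), 323--338.
\bibitem{Arn} V. I. Arnold, \emph{Sur la topologie des \'ecoulements stationnaires des fluides parfaits}, C. R. Acad. Sci. Paris 261 (1965), 17--20.
\bibitem{Geo} L. Bessi\`eres, G. Besson, M. Boileau, S. Maillot, J. Porti, \emph{Geometrisation of 3-manifolds}, European Math. Soc., 2010.
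\bibitem{BDG} J.-D. Boissonnat, R. Dyer, A. Ghosh, \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. 18 (2018), 399--431.
\bibitem{Ca} R. Cardona, \emph{The topology of Bott integrable fluids}, Discrete Contin. Dyn. Syst. 42 (2022); arXiv:2006.16880.
\bibitem{Car} H. Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France 85 (1957), 77--99.
\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.
\bibitem{CV} K. Cieliebak, E. Volkov, \emph{A note on the stationary Euler equations of hydrodynamics}, Ergodic Theory Dynam. Systems 37 (2017), 454--480.
\bibitem{CT} F. Costantino, D. Thurston, \emph{3-manifolds efficiently bound 4-manifolds}, J. Topol. 1 (2008), 703--745.
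\bibitem{EG} J. Etnyre, R. Ghrist, \emph{Stratified integrals and unknots in inviscid flows}, Contemp. Math. 246 (1999), 99--111.
\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem{Fr} R. Frigerio, \emph{Bounded cohomology of discrete groups}, Amer. Math. Soc., 2017.
\bibitem{GHS} H. Geiges, J. Hedicke, M. Sa\u{g}lam, \emph{Bott-integrable Reeb flows on 3-manifolds}, J. Lond. Math. Soc. 109 (2024); arXiv:2302.07701.
\bibitem{Gra} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958), 460--472.
\bibitem{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.
\bibitem{HLM} H. M. Hilden, M. T. Lozano, J. M. Montesinos, \emph{The Whitehead link, the Borromean rings and the knot $9_{46}$ are universal}, Collect. Math. 34 (1983), 19--28.
\bibitem{HP} C. O. Y. Hui, J. S. Purcell, \emph{On the geometry of rod packings in the 3-torus}, Bull. Lond. Math. Soc. 56 (2024).
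\bibitem{KR} T. Kobayashi, Y. Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, Contemp. Math. 560 (2011), 27--42.
\bibitem{Le} E. Lerman, \emph{Contact cuts}, Israel J. Math. 124 (2001), 77--92.
\bibitem{Ly} H. Lyon, \emph{Torus knots in the complements of links and surfaces}, Michigan Math. J. 27 (1980), 39--46.
\bibitem{Ma} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.
\bibitem{P} D. Peralta-Salas, \emph{Selected topics on the topology of ideal fluid flows}, Int. J. Geom. Methods Mod. Phys. 13 (2016).
\bibitem{PRT} D. Peralta-Salas, A. Rechtman, F. Torres de Lizaur, \emph{A characterization of 3D steady Euler flows using commuting zero-flux homologies}, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1904.00960.
\bibitem{Sa} E. Samperton, \emph{Free actions on surfaces that do not extend to arbitrary actions on 3-manifolds}, C. R. Math. 360 (2022), 161--167.
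\bibitem{Sch} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. 197 (1988), 177--199.
\bibitem{Su} I. Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. 139 (1911), 155--250.
\bibitem{So} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981), 445--454.
\bibitem{Th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979, Chapters 5 and 6.
\bibitem{V} J. Vey, \emph{Sur le lemme de Morse}, Invent. Math. 40 (1977), 1--9.
\bibitem{ZM} N. T. Zung, N. V. Minh, \emph{Geometry of nondegenerate $\R^n$-actions on $n$-manifolds}, J. Math. Soc. Japan 66 (2014), 839--894.
\end{thebibliography}

\end{document}
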